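\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\D}{{\mathcal E}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\IE}{{\mathbb E}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\title{Early covering, late points and random interlacements on arbitrary graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, for an arbitrary finite graph, how unlikely it is that random walk has no late (unvisited) points at a given time~$t$. Let $\eta$ be the Gaussian free field of the graph and $\Theta=\frac12\sum_x\deg(x)(\eta(x)-\min\eta)^2$. After a change of~$t$ by a factor $1\pm\eps$, the logarithms of the probabilities of $\{\text{cover time}\le t\}$ and $\{\Theta\le t\}$ agree up to a factor logarithmic in the number of vertices, and this factor cannot be removed. This is a large deviation counterpart of the theorem of Ding, Lee and Peres. The walk attains the bound by imitating random interlacements on a tilted network. As consequences, we find the optimal decay of the rate in Benjamini's conjecture on linear cover times, show that every $N$-vertex graph has at least $N^{1-\alpha-o(1)}$ late points at time $\alpha N\ln N$, and prove a law of large numbers for the occupation measure of the walk conditioned to cover early.
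\\[.3cm]\textbf{Keywords:} cover time, late points, large deviations, random interlacements, Gaussian free field
\\[.3cm]\textbf{AMS 2020 subject classifications:} Primary 60J27, 60F10. Secondary 60G15, 05C81.
\end{abstract}

\section{Introduction}
\label{s_intro}

This section presents the question and its answer without technical details.

\subsection{Late points on the torus}

Simple random walk on the torus $\Z_n^2$ needs about $\frac4\pi n^2\ln^2n$ steps to visit every site~\cite{DPRZ04}. At time $t_\alpha=\frac{4\alpha}{\pi}n^2\ln^2n$ with $\alpha<1$, there remain $n^{2(1-\alpha)+o(1)}$ unvisited sites, the \emph{late points}~\cite{DPRZ06}. Comets, Popov and Vachkovskaia~\cite{CPV16} identified the picture around one of them. It is given by random interlacements on the lattice with conductances $a(x)a(y)$, where $a$ is the potential kernel. The typical end of the covering process in two dimensions is now understood down to its limit law~\cite{LS26,Zho26,DRZ26}.

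A complementary question is what it costs to have no late points at all at such a time. For the cover time~$\T$ of~$\Z_n^2$, it was proved in~\cite{CGPV13} that
\begin{equation}
\label{cgpv}
 P[\T\le t_\alpha]=\exp\big(-n^{2(1-\sqrt\alpha)+o(1)}\big).
\end{equation}
Tori of higher dimension are treated in~\cite{GdH14,LSX}, and independent planar excursions in~\cite{CP26}. The arguments in these works rest on the Euclidean geometry of the space being covered.

\subsection{Cover times of general graphs}

For the \emph{typical} cover time there is a theory that needs no geometry. Ding, Lee and Peres~\cite{DLP12} showed that the mean cover time $t_{\rm cov}$ of any graph is comparable to $|E|(\IE\max\eta)^2$, where $E$ is the edge set and $\eta$ is the Gaussian free field. Ding~\cite{Din14} and Zhai~\cite{Zha18} obtained the sharp constant when the maximal hitting time $t_{\rm hit}$ is negligible. Zhai's concentration inequality bounds the probability of early covering by $\exp(-O(t_{\rm cov}/t_{\rm hit}))$. On a graph with~$N$ vertices this is never better than a power of~$N$, so it does not reach estimates such as~\eqref{cgpv}.

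At the other extreme, Benjamini conjectured that covering any graph in $aN$ steps has probability at most $e^{-r(a)N}$ with $r(a)>0$. This was proved for bounded degrees by Benjamini, Gurel-Gurevich and Morris~\cite{BGM13}, and in general by Dubroff and Kahn~\cite{DK25}. To our knowledge, the true decay of~$r(a)$ was not known. Nor was there a general description of the probability of covering at times between $aN$ and~$t_{\rm cov}$.

We give such a description. Lift the free field until it is nonnegative, and let $\Theta$ be half of its squared $\ell^2$-norm, weighted by the degrees. Theorem~\ref{t_main} says that, on every graph, $\T$ and~$\Theta$ have the same lower tail, up to a factor $1\pm\eps$ in time and an unavoidable logarithmic factor in the exponent. It follows that $r(a)=e^{-(1+o(1))a}$, as for the complete graph. The theorem does not give the constant in the exponent, and on tori it does not replace finer results such as those of~\cite{LSX}.

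The upper bound on the probability uses Lupu's coupling~\cite{Lup16}, first applied to cover times in~\cite{Zha18}. We apply it to a walk killed at a rate adapted to the cost of the event. For the lower bound, the Gaussian problem supplies a function~$u$, and we run random interlacements with conductances tilted by $u(x)u(y)$. Such tilts appear in~\cite{CPV16} and, for large deviations, in~\cite{LS14}. We show that few trajectories suffice to remove all late points. We then show that, on any graph, few trajectories can be joined into one cheaply and with almost no loss of time.

\medskip
\textbf{Organisation of the paper}: Section~\ref{s_early} contains the main theorem and its consequences. Section~\ref{s_inter} describes the covering strategy and the conditioned walk. The tools are developed in Section~\ref{s_aux} and put together in Section~\ref{s_proofs}.

\section{Definitions and results}
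\label{s_results}

Throughout, $C$ denotes an absolute constant and $C_\eps$ a constant depending only on~$\eps$. Both may change from line to line.

\subsection{Early covering: definitions, estimates}
\label{s_early}

A \emph{network} is a finite connected graph without loops, with vertex set~$V$, $N=|V|\ge2$, and conductances $c_{xy}=c_{yx}\ge1$ on its edges. The lower bound~$1$ is only a normalisation, and $c_{xy}=0$ for non-edges. Put
\[
 c_x=\sum_yc_{xy},\qquad m=\sum_xc_x .
\]
For an unweighted graph, $c_x$ is the degree and $N\le m\le N^2$.

The walk $(X_s,s\ge0)$ jumps at rate~$1$, from $x$ to~$y$ with probability $c_{xy}/c_x$. Its law is $P_x$ when it starts at~$x$, and~$P$ when it starts from the stationary distribution $(c_x/m)$. Let $H_A$ be the entrance time of a set or vertex~$A$. The cover time and the set of late points are
\[
 \T=\max_yH_y,\qquad U_t=\{y:H_y>t\}.
\]
For $f:V\to\R$, write
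\[
 \|f\|^2=\sum_xc_xf(x)^2,\quad
 \D(f)=\sum_{\{x,y\}}c_{xy}\big(f(x)-f(y)\big)^2,\quad
 \Theta(f)=\tfrac12\|f-\min f\|^2 .
\]
The free field~$\eta$ has density proportional to $e^{-\D(f)/2}$ on $\{f:\sum c_xf(x)=0\}$. Since $\Theta$ ignores additive constants, the field could as well be pinned at a vertex. We compare the rates
\[
 I(t)=-\ln P[\T\le t],\quad I_x(t)=-\ln P_x[\T\le t],\quad
 J(t)=-\ln\IP[\Theta(\eta)\le t].
\]

\begin{theo}
\label{t_main}
Let $\eps\in(0,1)$. On every network,
\begin{itemize}
\item[(i)] $J\big((1+\eps)t\big)\le C_\eps\big(1+I(t)\big)$ for all $t>0$;
\item[(ii)] $I_x\big((1+\eps)t\big)\le C_\eps\big(1+J(t)\big)\ln m$ for all $t\ge1$ and $x\in V$.
\end{itemize}
\end{theo}

\begin{rem}
\label{r_main}
\begin{enumerate}
\item We have $I(t)\le I_x(t)+\ln m$ and $I(t)\le\max_xI_x(t)$. So the starting point plays essentially no role.

\item The factor $\ln m$ is necessary. Attach a pendant vertex to each vertex of the complete graph~$K_n$. Modulo constants, the field on~$K_n$ consists of independent Gaussians of variance $1/n$, and its increments along the pendant edges are independent standard Gaussians. With probability at least $3^{-n}/2$, for large~$n$, all these increments lie in $[0,1]$ and $\Theta(\eta)\le Cn\ln n$. Thus $J(n^{3/2})\le Cn$. The walk, however, enters pendant vertices at rate at most $1/n$ and must do so $n-1$ times. Hence $I(2n^{3/2})\ge(\frac12-o(1))n\ln n$.

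\item The set $\{f:\Theta(f)\le t\}$ is convex. The theorem therefore turns early covering into a question about the Gaussian measure of an explicit convex set.

\item If the discrete-time walk covers in $t$ steps, then $\T\le t$ with conditional probability at least~$\frac12$. Conversely, $X$ makes more than $(1+\eps)t$ jumps by time~$t$ with probability at most $e^{-\eps^2t/3}$. So our upper bounds on covering probabilities transfer to discrete time, and the lower bounds do whenever they exceed $2e^{-\eps^2t/3}$.
\end{enumerate}
\end{rem}

On the complete graph, $P[\T\le t]=(1-e^{-t/(N-1)})^{N-1}$. No network does substantially better.

\begin{theo}
\label{t_universal}
Let $\eps\in(0,1)$. On every network and for all $t>0$,
\[
 P[\T\le t]\le C_\eps\exp\Big(-C_\eps^{-1}Ne^{-(1+\eps)t/N}\Big).
\]
\end{theo}

On an unweighted graph the same holds from any starting point, with an extra factor~$N^2$. Taking $t=aN$ and $N$ large gives the theorem of~\cite{DK25} with the optimal rate $r(a)=e^{-(1+o(1))a}$. Taking $t=\alpha N\ln N$ gives Feige's lower bound on cover times~\cite{Fei95}, with the optimal failure probability $\exp(-N^{1-\alpha+o(1)})$.

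The rate~$J$ also bounds the number of late points from below.

\begin{cor}
\label{c_late}
If $t\ge1$ and $\ln m\le k\le J((1+\eps)t)/C_\eps$, then
\[
 P_x\big[|U_t|\le k/\ln m\big]\le e^{-k}\qquad\text{for all }x .
\]
In particular, let $\alpha\in(0,1)$ and $0<\eps<1-\alpha$. On every large enough unweighted graph, from any starting point, $|U_{\alpha N\ln N}|\ge N^{1-\alpha-\eps}$ with probability at least $1-\exp(-N^{1-\alpha-\eps})$.
\end{cor}

For explicit estimates, let $0=\lambda_1<\lambda_2\le\dots\le\lambda_N$ be the eigenvalues of minus the generator of~$X$. For $q>0$ define
\[
 g_q(x,y)=\frac1{c_y}\int_0^\infty e^{-qs}P_x[X_s=y]\,ds,\qquad
 \tau(q)=\sum_xc_xg_q(x,x)=\sum_{i\ge1}\frac1{\lambda_i+q}.
\]

\begin{cor}
\label{c_trans}
On a vertex-transitive unweighted graph, for $p,q\in(0,1]$ and $t\ge C_\eps\tau(q)$,
\[
 \frac{pN}{C_\eps}e^{-(1+\eps)t/\tau(p)}-C_\eps\ln\frac2p
 \;\le\; I(t)\;\le\; C_\eps\Big(qt+Ne^{-(1-\eps)t/\tau(q)}\Big)\ln^2N .
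\]
\end{cor}

Suppose, for example, that $\tau(N^{-\beta})\sim\tau_N$ for all $\beta\in(0,1)$, with $\tau_N$ not depending on~$\beta$. This is the case for hypercubes, transitive expanders and tori of dimension at least three. Taking $p=N^{-\beta}$ with $\beta$ near~$0$ and $q=N^{-\beta}$ with $\beta$ near~$1$, we get
\begin{equation}
\label{transient}
 I(\alpha\tau_N\ln N)=N^{1-\alpha+o(1)},\qquad\alpha\in(0,1).
\end{equation}
On $\Z_n^2$ we have instead $\tau(N^{-\beta})\sim\frac\beta\pi N\ln N$. The upper bound on $I(t_\alpha)$ becomes $N^{o(1)}(N^{1-\beta}+N^{1-\alpha/\beta})$, and $\beta=\sqrt\alpha$ gives the exponent in~\eqref{cgpv}.

\subsection{Tilted interlacements and their relationship with early covering}
\label{s_inter}

Fix $q>0$ and put $\D_q(f)=\D(f)+q\|f\|^2$, with the same symbol for the bilinear form. For a function~$\mu$ on~$V$, let $g_q\mu=\sum_yg_q(\cdot,y)\mu(y)$. Then $\D_q(g_q\mu,f)=\sum_x\mu(x)f(x)$.

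We call $u=g_q\mu$ a \emph{potential} if $\mu\ge0$ and $\mu\not\equiv0$. Let $P_a^T$ be the law of $(X_s,s\le T)$ under~$P_a$. Define a finite measure on trajectories of finite duration by
\begin{equation}
\label{df_nu}
 \nu=\frac12\sum_a\mu(a)\int_0^\infty e^{-qT}\,\frac{\mu(X_T)}{c_{X_T}}\,P_a^T\,dT .
\end{equation}
The jumps of these trajectories are those of the walk with conductances $c_{xy}u(x)u(y)$, where each~$x$ is also joined to a cemetery by the conductance $\mu(x)u(x)$.

\begin{df}
The \emph{interlacement tilted by~$u$} is the Poisson process of pairs (label, trajectory) with intensity $ds\otimes\nu$ on $s>0$. The \emph{vacant set}~$\V^s$ consists of the vertices missed by all trajectories with label at most~$s$. A trajectory is \emph{useful} if it visits a vertex missed by all trajectories with smaller labels. We write $M$ for the number of useful trajectories and~$S$ for their total duration.
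\end{df}

This is the construction of~\cite{Tei09}, with the cemetery in the role of infinity. By Lemma~\ref{l_cap} below,
\[
 \IP[A\subset\V^s]=e^{-s\capa(A)/2},\qquad
 \capa(A):=\min\{\D_q(f):f\ge u\text{ on }A\}.
\]
The useful trajectories cover~$V$ almost surely. The next result is the main step towards Theorem~\ref{t_main}~(ii).

\begin{theo}
\label{t_inter}
For every network, $t>0$ and $\eps\in(0,1)$, there are $q$ and a potential~$u$ such that
\[
 \IE M\le C_\eps\big(1+J(t)\big),\qquad \IE S\le(1+\eps)t .
\]
\end{theo}

Here is the heuristic behind these results. Let $c_x\ell^t(x)$ be the time spent at~$x$ up to time~$t$. The function $\sqrt{2\ell^t}$ behaves like a free field, its squared norm is~$2t$, and covering means that it is positive. This suggests comparing $\T$ with~$\Theta$. An event of probability $e^{-k}$ can impose about $k$ constraints, which is enough to freeze the slowest $k$ modes of the field. We model this by killing the walk at a rate~$q$ such that $qt$ is a large multiple of~$k$. The frozen modes give the profile~$u$, and what fluctuates around it is a massive free field.

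The same picture describes the conditioned walk.

\begin{theo}
\label{t_cond}
Consider a sequence of networks and of times $t\ge2$ such that, for every $\eps\in(0,\frac12)$,
\[
 \frac{I((1-\eps)t)}{(1+I(t))\ln m}\to\infty .
\]
Then there are deterministic probability measures~$\sigma$ on~$V$, invariant under the automorphisms of the network, such that for every $\eps>0$
\[
 P\Big[\sum_x\Big|\frac{c_x\ell^t(x)}t-\sigma(x)\Big|>\eps\;\Big|\;\T\le t\Big]\to0 .
\]
\end{theo}

The hypothesis holds in the situations of~\eqref{cgpv} and~\eqref{transient}. In particular, the walk on $\Z_n^2$ conditioned to have no late points at time~$t_\alpha$ spreads its time uniformly over the sites, in total variation.

\section{Some auxiliary facts and estimates}
\label{s_aux}

\subsection{The massive free field}
\label{s_massive}

Let $\chi_1=m^{-1/2},\chi_2,\dots,\chi_N$ be eigenfunctions for the~$\lambda_i$, orthonormal for $\|\cdot\|$, and let $Z,Z_1,Z_2,\dots$ be independent standard Gaussians. The massive field
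\[
 \varphi=\sum_{i\ge1}(\lambda_i+q)^{-1/2}Z_i\chi_i
\]
has covariance~$g_q$ and density proportional to $e^{-\D_q/2}$. The field~$\eta$ is obtained by setting $q=0$ and omitting the first term. With $D(q)=\sum_{i\ge2}\ln(1+q/\lambda_i)$, we have
\begin{equation}
\label{tauD}
 \IE\|\varphi\|^2=\tau(q),\qquad 1\le q\tau(q)\le1+D(q).
\end{equation}
The density of $\varphi^\perp=\varphi-q^{-1/2}Z_1\chi_1$ with respect to the law of~$\eta$ is at most $e^{D(q)/2}$. Hence
\begin{equation}
\label{density}
 \IP[\Theta(\varphi)\le t]\le e^{D(q)/2-J(t)} .
\end{equation}
We also note that $\frac1{1+q}\le c_xg_q(x,x)\le\frac1q$.

In the next two proofs we enlarge the network by a vertex~$\partial$, joined to each~$x$ by the conductance~$qc_x$. An excursion from~$\partial$ is a stationary walk killed at rate~$q$.

\begin{lem}
\label{l_tree}
For all $q,t>0$ we have $D(q)\le I(t)+qt$.
\end{lem}

\begin{proof}
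By the Aldous--Broder theorem~\cite{Ald90,Bro89}, the first-entrance edges of the walk from~$\partial$ form a spanning tree whose probability is proportional to the product of its conductances. By the matrix-tree theorem, the total weight of all spanning trees is $\prod_xc_x\cdot q\prod_{i\ge2}(\lambda_i+q)$. The trees in which $\partial$ has degree one give the term linear in~$q$, so they have probability $e^{-D(q)}$. If the first excursion covers~$V$, the tree is of this kind. That event has probability at least $e^{-qt}P[\T\le t]$.
\end{proof}

\begin{lem}
\label{l_coupling}
Let $q,t>0$, $\psi=\varphi+\sqrt{2/(qm)}$, and $\Omega=\{f\ge0:\|f\|^2\le2t+4\tau(q)\}$. For every Borel set $F\subset\R^V$, with distances measured in $\|\cdot\|$,
\begin{equation}
\label{coupling}
 P\big[\T\le t,\ \sqrt{2\ell^t}\in F\big]\le
 e^{qt+3}\,\IP\big[\psi\in\Omega,\ \dist(\psi,F)\le2\sqrt{\tau(q)}\big].
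\end{equation}
Consequently,
\begin{equation}
\label{JI}
 J\big(t+2\tau(q)\big)\le\tfrac32\big(I(t)+qt\big)+3 .
\end{equation}
\end{lem}

\begin{proof}
We use the signed version of the second Ray--Knight theorem~\cite{EKMRS00,Lup16}; see Theorem~8 of~\cite{LST19} (arXiv numbering). Applied at the vertex~$\partial$ with local time $1/(qm)$, it says the following. Take a Poisson number, with mean~$1$, of independent stationary walks killed at rate~$q$, and let $c_x\ell(x)$ be their total time at~$x$. Let $\varphi'$ be an independent copy of~$\varphi$. Then $\psi$ can be constructed on an extension of this probability space so that
\[
 \psi^2=2\ell+(\varphi')^2,\qquad \psi>0\text{ at every visited vertex}.
\]

Consider the event that there is exactly one walk, that its lifetime is in $[t,t+1/q]$, that its restriction to $[0,t]$ realises the event on the left of~\eqref{coupling}, and that $\|\varphi'\|^2\le2\tau(q)$. Its probability is at least $e^{-1}\cdot e^{-qt}(1-e^{-1})\cdot\frac12\ge e^{-qt-3}$ times the left side of~\eqref{coupling}. On this event $\psi\ge\sqrt{2\ell^t}$, so
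\[
 \|\psi-\sqrt{2\ell^t}\|^2\le\|\psi\|^2-2t\le2/q+2\tau(q)\le4\tau(q).
\]
This proves~\eqref{coupling}. If $\psi\in\Omega$, then $\Theta(\varphi)=\Theta(\psi)\le\frac12\|\psi\|^2\le t+2\tau(q)$. Take $F=\R^V$ and apply~\eqref{density} and Lemma~\ref{l_tree} to get~\eqref{JI}.
\end{proof}

The next lemma extracts the profile~$u$ from the Gaussian problem.

\begin{lem}
\label{l_profile}
For each $\delta\in(0,1)$ there is $L(\delta)\ge1$ such that the following holds whenever $qt\ge L(\delta)(1+J(t))$.
\begin{itemize}
\item[(a)] There is a deterministic function $u_0$ with
\[
 \IP\big[\varphi+u_0\ge0,\ \|\varphi+u_0\|^2\le2(1+\delta)t\big]\ge e^{-\delta qt}.
\]
\item[(b)] We have $\tau(q)\le\delta t$.
\item[(c)] There are a potential $u=g_q\mu$ and a random function $w\ge0$, coupled with~$\varphi$, such that
\begin{gather}
 \D_q(u)\le2(1+\delta)qt,\qquad \mu(x)\ge\tfrac q2c_xu(x),\qquad
 u(x)^2\ge\frac{g_q(x,x)}{2\pi},\label{prop_u}\\
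 \varphi+u+w\ge0\ \text{ a.s.},\qquad \IE\D_q(w)\le\delta qt .\label{prop_w}
\end{gather}
\end{itemize}
\end{lem}

\begin{proof}
Put $k=1+J(t)$ and $K=qt$, and assume $K\ge Lk$. Below, $o(\cdot)$ refers to $L\to\infty$ and is uniform in everything else.

(a) Write $\eta=\varphi^\perp+\xi$, where $\xi$ is independent of~$\varphi$ and has variance $\lambda_i^{-1}-(\lambda_i+q)^{-1}$ in the mode $i\ge2$. Then $\D(\xi)$ is distributed as $\sum_{i\ge2}\frac q{\lambda_i+q}Z_i^2$, so $\IE e^{\D(\xi)/4}\le e^{q\tau(q)/2}$. Hence
\begin{equation}
\label{energy_xi}
 \D(\xi)\le2q\tau(q)+4k
\end{equation}
fails with probability at most~$e^{-k}$. Thus \eqref{energy_xi} and $\Theta(\eta)\le t$ hold together with probability at least $e^{1-k}-e^{-k}\ge e^{-k}$.

On this event, $\eta-\min\eta=\eta+b\chi_1$ with $0\le b\le\sqrt{2t}$. Round $b$ up to a multiple $b_0$ of~$q^{-1/2}$; there are at most $2+\sqrt{2K}$ possible values. Independently, $Z_1\in[0,1]$ with probability at least~$\frac13$, and then $\varphi+\xi+b_0\chi_1$ lies in the closed convex set
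\[
 \Omega'=\{f\ge0:\|f\|\le\sqrt{2t}+2q^{-1/2}\}.
\]
By the pigeonhole principle and Fubini's theorem, we can fix $b_0$ and a value of~$\xi$ satisfying~\eqref{energy_xi} so that $u_0=\xi+b_0\chi_1$ obeys
\[
 \IP[\varphi+u_0\in\Omega']\ge e^{-k'},\qquad k'=k+\ln(6+3\sqrt{2K})=o(K).
\]
Since $q^{-1/2}=o(\sqrt t)$, this proves~(a).

(b) The law of $\varphi$ conditioned on $\varphi+u_0\in\Omega'$ has relative entropy at most~$k'$. By Talagrand's transportation inequality~\cite{Tal96}, there is a random function~$h$ with $\varphi+u_0+h\in\Omega'$ a.s.\ and $\IE\D_q(h)\le2k'$. Put
\[
 v=u_0+\IE h,\qquad w=|h-\IE h| .
\]
By convexity $v\in\Omega'$. Also $\varphi+v+w\ge0$ and $\IE\D_q(w)\le2k'$.

Fix $A>0$ and let $\gamma_A=\IE(Z-A)_+^2$. If $v(x)^2\le A^2g_q(x,x)$, then
\[
 \IE w(x)^2\ge\IE(\varphi(x)+v(x))_-^2\ge\gamma_Ag_q(x,x).
\]
At all other vertices, $g_q(x,x)\le v(x)^2/A^2$. Summing with the weights~$c_x$,
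\[
 \tau(q)\le\frac{2k'}{q\gamma_A}+\frac{\|v\|^2}{A^2}\le\Big(\frac2{A^2}+o(1)\Big)t .
\]
As $A$ is arbitrary, $\tau(q)=o(t)$.

(c) Let $v_1=v+\IE w$. By~(b) and~\eqref{energy_xi}, $\D(u_0)=o(K)$. By Jensen's inequality, $\D_q(\IE h)$ and $\D_q(\IE w)$ are at most~$2k'$. Therefore $\D(v_1)=o(K)$ and $\|v_1\|^2\le(2+o(1))t$. Moreover, since $v\ge0$,
\[
 v_1(x)\ge v(x)+\IE(\varphi(x)+v(x))_-=\IE(\varphi(x)+v(x))_+\ge\sqrt{g_q(x,x)/2\pi}.
\]
Let $u$ minimise $\D_{q/2}$ over $\{f\ge v_1\}$. Then $\D_{q/2}(u,\mathbf 1_x)\ge0$ for all~$x$, so $\mu(x):=\D_q(u,\mathbf 1_x)\ge\frac q2c_xu(x)$. Finally,
\[
 \D_q(u)\le2\D_{q/2}(u)\le2\D(v_1)+q\|v_1\|^2\le(2+o(1))K ,
\]
and $\varphi+u+w\ge0$ because $u\ge v$.
\end{proof}

We will also need an explicit lower bound on~$J$.

\begin{lem}
\label{l_Jlower}
Let $\eps\in(0,1)$, $p\in(0,1]$ and $\gamma=\min_xc_xg_p(x,x)$. For all $t>0$,
\[
 J(t)\ge\frac{pN}{C_\eps}\exp\Big(-(1+\eps)\frac t{\gamma N}\Big)-C_\eps\ln\frac2p .
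\]
\end{lem}

\begin{proof}
We may assume $\eps\le\frac12$. Since $\gamma\ge\frac12$ and $J$ is nonincreasing, we may also assume $t\ge N$. Let $q=L(\eps)(1+J(t))/t$. If $q>p$, then $1+J(t)\ge pN/L(\eps)$ and we are done. So let $q\le p$; then $g_q-g_p$ is positive semidefinite.

The symmetric weights $c_xc_yg_p(x,y)$, $x\ne y$, have row sums at most $c_x/p$. Split $V$ into $r=\lceil2/(\eps p)\rceil$ classes so as to minimise the total weight inside the classes. No vertex gains by changing class, so the weight from~$x$ to its own class is at most $\eps c_x/2$. By diagonal dominance, the covariance matrix of $(\sqrt{c_x}\varphi(x),x\in B)$ is at least $\kappa^2$ times the identity for each class~$B$, where $\kappa^2=(1-\eps)\gamma$. With $u_0$ from Lemma~\ref{l_profile}~(a), we can thus write
\[
 \sqrt{c_x}\,\big(\varphi(x)+u_0(x)\big)=f_x-\kappa Z_x,\qquad x\in B,
\]
where the $Z_x$ are independent standard Gaussians, independent of~$f$.

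Call $x$ \emph{low} if $\sqrt{c_x}(\varphi(x)+u_0(x))\le b:=(1+\eps)\sqrt{2t/N}$. On the event in Lemma~\ref{l_profile}~(a), at least $\eps N/2$ vertices are low. The numbers $n_B=|B|+N/r$ sum to~$2N$. So some class~$B$ has at least $\eps n_B/4$ low vertices, while $\varphi+u_0\ge0$ on~$B$.

Fix $B$ and condition on~$f$. Choose $R=R(\eps)$ with $2\,\IP[Z>R]^{\eps/8}\le e^{-1}$, and set $\theta=\IP[Z>b/\kappa+R]$. If at least $\eps n_B/8$ vertices of~$B$ have $f_x\le b+\kappa R$, then $\varphi+u_0\ge0$ on~$B$ has probability at most $e^{-\theta\eps n_B/8}$. Otherwise the event requires $Z_x>R$ for at least $\eps n_B/8$ vertices, which has probability at most $e^{-n_B}$. Summing over the classes,
\[
 e^{-\eps L(\eps)(1+J(t))}\le r\exp\big(-\theta\eps N/(8r)\big).
\]
It remains to use $\theta\ge C_\eps^{-1}\exp(-(1+\eps)b^2/2\kappa^2)$ and to rename~$\eps$.
\end{proof}

\subsection{Capacities and the vacant set}
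\label{s_capacities}

Fix $q$ and a potential $u=g_q\mu$. Let $W_A$ be the set of trajectories that visit~$A$, and let $T$ denote the duration of a trajectory.

\begin{lem}
\label{l_cap}
For each $A\subset V$ there is $e_A\ge0$, supported on~$A$, such that:
\begin{itemize}
\item[(i)] $\capa(A)=\sum_xe_A(x)u(x)=2\nu[W_A]$, and $\capa(\{x\})=u(x)^2/g_q(x,x)$;
\item[(ii)] $\capa(B)\ge\sum_{x\in B}e_A(x)u(x)$ for $B\subset A$;
\item[(iii)] $\int T\,d\nu=\frac12\|u\|^2$, and, if $\mu(x)\ge\frac q2c_xu(x)$ for all~$x$, then $\int_{W_A}T\,d\nu\le\frac2q\capa(A)$.
\end{itemize}
Moreover, for every $w\ge0$,
\begin{equation}
\label{mazya}
 \int_0^\infty r\capa\{w\ge ru\}\,dr\le6\,\D_q(w).
\end{equation}
\end{lem}

\begin{proof}
Let $g^A$ be the Green function of the walk that is also killed on~$A$. Put $e_A(z)=\sum_y\mu(y)E_y[e^{-qH_A};X_{H_A}=z]$ and $u_A=g_qe_A$. By the Markov property and symmetry, $u_A=u-g^A\mu$. In particular $u_A=u$ on~$A$. Hence
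\[
 2\nu[W_A]=\sum\mu\,u_A=\sum e_Au=\D_q(u_A).
\]
If $f\ge u$ on~$A$, then $\D_q(u_A)\le\sum e_Af=\D_q(u_A,f)$. By Cauchy--Schwarz, $u_A$ attains the minimum defining $\capa(A)$. For a singleton, $e_{\{x\}}(x)=u(x)/g_q(x,x)$. This gives~(i). For~(ii), note that
\[
 \sum_{x\in B}e_A(x)u(x)\le\sum e_Au_B=\sum e_Bu_A=\capa(B).
\]

By the Markov property, the $\nu$-integral of the time spent at~$x$ is $\frac12c_xu(x)^2$. For the trajectories avoiding~$A$, the same holds with $u-u_A$ in place of~$u$. Therefore
\[
 \int_{W_A}T\,d\nu=\tfrac12\|u\|^2-\tfrac12\|u-u_A\|^2
 \le\sum_xc_xu(x)u_A(x)\le\frac2q\sum\mu\,u_A ,
\]
which proves~(iii).

Inequality~\eqref{mazya} is Maz'ya's capacitary inequality~\cite{Maz11}, and we recall its proof. For any~$f$,
\[
 \D_q(uf)=\sum_{\{x,y\}}c_{xy}u(x)u(y)\big(f(x)-f(y)\big)^2+\sum_x\mu(x)u(x)f(x)^2 .
\]
Take $f=w/u$ and $f_j=\min((f-2^j)_+,2^j)$ for $j\in\Z$. These functions are nonnegative, they sum to~$f$, and their increments along any edge have the same sign. So $\sum_j\D_q(uf_j)\le\D_q(w)$. Since $f_j=2^j$ on $\{f\ge2^{j+1}\}$, we get $\sum_j4^j\capa\{f\ge2^{j+1}\}\le\D_q(w)$, and \eqref{mazya} follows.
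\end{proof}

We can now bound the capacity of the late points of the interlacement.

\begin{lem}
\label{l_vacant}
Assume that $u(x)^2\ge g_q(x,x)/2\pi$ for all~$x$, and that $\varphi+u+w\ge0$ for a random $w\ge0$. Then, for $\eps\in(0,1)$,
\[
 \int_{(1+2\eps)^2}^\infty\IE\capa(\V^s)\,ds\le288\,\eps^{-2}\,\IE\D_q(w).
\]
\end{lem}

\begin{proof}
Let $c_x\ell_s(x)$ be the time spent at~$x$ by the trajectories with label at most~$s$, and let $\varphi'$ be an independent copy of~$\varphi$. We use the following form of the isomorphism theorem of~\cite{EKMRS00,Szn12}:
\begin{equation}
\label{iso}
 2\ell_s+(\varphi')^2\overset{\rm law}=(\varphi+\sqrt s\,u)^2 .
\end{equation}
To check it, let $F\ge0$, and let $g^F$ be the Green function of the form $\D_q(f)+\sum Ff^2$. By the Feynman--Kac formula,
\[
 \IE e^{-\sum F\ell_s}=\exp\Big(\frac s2\sum\mu\,(g^F\mu-g_q\mu)\Big).
\]
By the Cameron--Martin formula, this is also the ratio of $\IE e^{-\frac12\sum F(\varphi+\sqrt su)^2}$ to $\IE e^{-\frac12\sum F\varphi^2}$.

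Let $s=(1+2r)^2$ with $r\ge\eps$, and couple so that \eqref{iso} holds almost surely. As in~\cite{DLP12,Din14}, we exploit the independence of $\varphi'$ from the unvisited set. Put
\[
 B=\{x\in\V^s:|\varphi'(x)|\le ru(x)\}.
\]
Given $\V^s$, each of its points belongs to~$B$ with probability at least $\IP[|Z|\le\eps/\sqrt{2\pi}]\ge\eps/4$. By Lemma~\ref{l_cap}~(ii), $\IE\capa(B)\ge\frac\eps4\IE\capa(\V^s)$. On~$B$ we have $\varphi+(1+2r)u\le ru$, that is, $\varphi+u\le-ru$. Hence
\[
 \tfrac\eps4\,\IE\capa(\V^s)\le\IE\capa\{\varphi+u\le-ru\}\le\IE\capa\{w\ge ru\}.
\]
Integrate, using $ds\le12\eps^{-1}r\,dr$ and~\eqref{mazya}.
\end{proof}

\subsection{Joining several walks into one}
\label{s_joining}

Let $d_q(x,y)=-\ln E_xe^{-qH_y}$. By the strong Markov property, $d_q$ satisfies the triangle inequality. The key fact is that, for a reversible walk, $d_q$ grows sublinearly in~$q$. Thus any journey can be made much faster at a comparable cost. The use of complex analysis here is in the spirit of~\cite{CS08}.

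\begin{lem}
\label{l_speed}
For $A>1$, $q>0$ and all $x,y$,
\[
 d_{Aq}(x,y)\le\tfrac\pi2A^{2/3}\big(d_q(x,y)+\ln2m\big).
\]
\end{lem}

\begin{proof}
Assume $x\ne y$, and let $Q$ be minus the generator of the walk killed at~$y$. It is self-adjoint and positive for $\|\cdot\|$. For $z>0$,
\[
 h(z):=E_xe^{-zH_y}=1-\big(z(z+Q)^{-1}\mathbf 1\big)(x).
\]
The right side is analytic in the sector $|\arg z|<3\pi/4$, where $z(z+Q)^{-1}$ has norm at most~$\sqrt2$. So $|h|\le1+\sqrt{2m}\le2m$ there.

The function $F(\zeta)=h(Aq\zeta^{3/2})/2m$ is therefore bounded by~$1$ in the right half-plane. It is bounded by $h(Aq)$ on the slit $[1,\infty)$, because $h$ decreases on the positive axis. The harmonic measure of the slit from $\zeta\in(0,1)$ is $\frac2\pi\arcsin\zeta\ge\frac2\pi\zeta$. By the two-constants theorem, $\ln F(\zeta)\le\frac2\pi\zeta\ln h(Aq)$. Take $\zeta=A^{-2/3}$.
\end{proof}

The commute time across an edge is at most~$m$. Going around a spanning tree gives $E_x\T\le m^2$, so
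\begin{equation}
\label{trivial}
 I_x(2m^2)\le\ln2 .
\end{equation}

\begin{prop}
\label{p_join}
Let $t\ge1$, $k\ge0$ and $\eps\in(0,1)$. Suppose that $n$ independent walks, started at $a_1,\dots,a_n$ and run for times $T_1,\dots,T_n\ge0$ with $\sum T_i\le t$, together cover~$V$ with probability at least~$e^{-k}$. Then, for all~$x$,
\[
 I_x\big((1+\eps)t\big)\le C_\eps(k+n\ln m).
\]
\end{prop}

\begin{proof}
Put $R=k+n\ln m\ge\ln2$. By~\eqref{trivial} we may assume $t\le2m^2$. We may also assume $R\le N\ln m$, since $N$ walks of duration zero cover~$V$ surely. Then $q:=R/t\in[m^{-4},m^2]$. Write $d=d_q$. From $e^{-d(y,z)}=g_q(y,z)/g_q(z,z)$, and from the first jump of the walk, we get
\begin{equation}
\label{dsym}
 |d(y,z)-d(z,y)|\le C\ln m,\qquad d(y,z)\le C\ln m\ \text{ if }c_{yz}>0 .
\end{equation}

We first show that the given walks are short for~$d$. Define
\[
 Y_i=\max\sum_{j=1}^p\big(d(y_{j-1},y_j)-2\ln m\big),
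\]
where the maximum is over $p\ge0$ and sequences $a_i=y_0,y_1,\dots,y_p$ that the $i$th walk visits in this order. A given sequence is so visited with probability at most $\exp(qT_i-\sum_jd(y_{j-1},y_j))$. Hence
\[
 \IE e^{Y_i}\le e^{qT_i}\sum_{p\ge0}N^pm^{-2p}\le2e^{qT_i},
\]
and $\IP[\sum Y_i>3R]\le2^ne^{-2R}\le\frac12e^{-k}$. Let $\mathcal A$ be the event that the walks cover~$V$ and $\sum Y_i\le3R$. Then $\IP[\mathcal A]\ge\frac12e^{-k}$.

Next we order the starting points, using one fixed realisation in~$\mathcal A$. The $n$ ranges cover a connected graph. So they can be joined in a tree by $n-1$ links, each link being a pair of equal or adjacent vertices taken from two of the ranges. On each walk, mark its starting point and its link ends. Also mark $x$ on one walk that visits it. Join consecutive marks along each walk, and join the two ends of each link. This is a tree with at most $3n$ edges. By the definition of~$Y_i$ and~\eqref{dsym}, its total $d$-length, counted in both directions, is at most $2\sum Y_i+Cn\ln m\le CR$. Go around this tree from~$x$, and renumber the walks in the order in which their starting points appear. With $a_0=x$, the triangle inequality gives the deterministic bound $\sum_{i=1}^nd(a_{i-1},a_i)\le CR$.

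Let $b_i$ be the endpoint of the $i$th walk, and $b_0=x$. We have $d(b_i,a_i)\le Y_i+C\ln m$. So, for \emph{every} realisation in~$\mathcal A$,
\begin{equation}
\label{tour}
 \sum_{i=1}^nd(b_{i-1},a_i)\le CR .
\end{equation}

Now run one walk from~$x$ as follows: wait until it hits~$a_1$, observe it for time~$T_1$, wait until it hits~$a_2$, observe it for time~$T_2$, and so on. By the strong Markov property, the observed pieces are distributed as the $n$ given walks. Conditionally on them, the waiting times are independent, the $i$th being distributed as $H_{a_i}$ under~$P_{b_{i-1}}$. Let $\Sigma$ be their sum. By Lemma~\ref{l_speed} and~\eqref{tour}, on~$\mathcal A$ the conditional expectation of $e^{-Aq\Sigma}$ is at least $\exp(-C_1A^{2/3}R)$, with $C_1$ absolute. Choose $A=A(\eps)>1$ with $\eps A\ge C_1A^{2/3}+1$. On~$\mathcal A$, the conditional probability of $\Sigma\le\eps t$ is then at least
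\[
 e^{-C_1A^{2/3}R}-e^{-\eps AR}\ge\tfrac12e^{-C_1A^{2/3}R}.
\]
When $\mathcal A$ occurs and $\Sigma\le\eps t$, we have $\T\le(1+\eps)t$.
\end{proof}

\section{Proofs of the main results}
\label{s_proofs}

We begin with the upper bounds on the probability of covering, then construct the strategy, and finally treat the corollaries and the conditioned walk.

\subsection{Proofs of the upper bounds}

\begin{proof}[Proof of Theorem~\ref{t_main} (i)]
Put $k=1+I(t)$. For $q=k/t$, Lemma~\ref{l_tree} and~\eqref{tauD} give $\tau(q)\le2t$. So \eqref{JI} yields the rough bound
\begin{equation}
\label{rough}
 1+J(5t)\le6k .
\end{equation}
Now take $q=2L(\eps/10)k/t$. By~\eqref{rough}, Lemma~\ref{l_profile}~(b) applies at time~$5t$ and gives $\tau(q)\le\eps t/2$. A second application of~\eqref{JI} shows that
\[
 J((1+\eps)t)\le\tfrac32\big(I(t)+qt\big)+3\le C_\eps k. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_universal}]
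Apply Lemma~\ref{l_Jlower} with $p=\eps$, for which $\gamma\ge1/(1+\eps)$. With Theorem~\ref{t_main}~(i), this gives
\[
 I(t)\ge C_\eps^{-1}Ne^{-(1+\eps)^3t/N}-C_\eps .
\]
The claim follows on renaming~$\eps$.
\end{proof}

\subsection{Proofs for the covering strategy}

\begin{proof}[Proof of Theorem~\ref{t_inter}]
Let $\eps\le\frac1{10}$ and $\delta=\eps^3/600$. Put
\[
 K=L(\delta)(1+J(t)),\qquad q=K/t,\qquad s_0=(1+2\eps)^2,
\]
and take $u,w$ from Lemma~\ref{l_profile}~(c). By Lemma~\ref{l_vacant},
\[
 \int_{s_0}^\infty\IE\capa(\V^s)\,ds\le\eps K/2 .
\]
A trajectory with label~$s$ is useful exactly when it visits the set left vacant by smaller labels. Bound the contribution of the labels below~$s_0$ by that of all trajectories with such labels. The compensation formula for Poisson processes and Lemma~\ref{l_cap} give
\begin{align*}
 \IE M&\le\frac{s_0}2\D_q(u)+\frac12\int_{s_0}^\infty\IE\capa(\V^s)\,ds\le2K,\\
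 \IE S&\le\frac{s_0}2\|u\|^2+\frac2q\int_{s_0}^\infty\IE\capa(\V^s)\,ds\le(1+6\eps)t .
\end{align*}
Here we used $q\|u\|^2\le\D_q(u)\le2(1+\delta)K$. The theorem follows on renaming~$\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_main} (ii)]
If $t\ge2m^2$, use~\eqref{trivial}. If $1+J(t)\ge N$, use Proposition~\ref{p_join} with $N$ walks of duration zero. Otherwise, keep the notation of the previous proof. Then $t\le2m^2$ and $q\le K\le C_\eps m$.

Put $t'=(1+8\eps)t$. By Markov's inequality, $\IP[S>t']\le1-\eps$ and $\IP[M>4K/\eps]\le\eps/2$. Since $1\le M\le N$, there is $n\le4K/\eps$ with
\begin{equation}
\label{goodn}
 \IP[M=n,\ S\le t']\ge\frac\eps{2N}.
\end{equation}

List the useful trajectories by increasing label. Given the first few, with uncovered set $A\ne\emptyset$, the next one has law $\nu[\,\cdot\mid W_A]$. By Lemma~\ref{l_cap}~(i) and~\eqref{prop_u}, $\nu[W_A]\ge1/4\pi$. Also,
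\[
 \mu(y)^2=\D_q(u,\mathbf 1_y)^2\le\D_q(u)(1+q)c_y\le C_\eps m^3 .
\]
In view of~\eqref{df_nu}, the conditional law of each useful trajectory is thus bounded by the measure $C_\eps m^3\sum_a\int_0^\infty P_a^T\,dT$.

Let $\theta$ be the supremum of the probability that $n$ independent walks cover~$V$, over all starting points and all durations with sum at most~$t'$. By the last bound, the left side of~\eqref{goodn} is at most $(C_\eps m^3Nt')^n\theta$. Hence $\theta\ge m^{-C_\eps n}$. Proposition~\ref{p_join} now gives
\[
 I_x\big((1+\eps)t'\big)\le C_\eps n\ln m\le C_\eps\big(1+J(t)\big)\ln m ,
\]
which is the claim after renaming~$\eps$.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{c_late}]
Let $r=\lfloor k/\ln m\rfloor$ and suppose that $P_x[|U_t|\le r]>e^{-k}$. Then there are vertices $y_1,\dots,y_r$ such that
\[
 P_x\big[U_t\subset\{y_1,\dots,y_r\}\big]\ge e^{-k}N^{-r}\ge e^{-2k}.
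\]
Add walks of duration zero at these vertices. Proposition~\ref{p_join} gives $I((1+\eps/3)t)\le C_\eps k$, and then Theorem~\ref{t_main}~(i) gives $J((1+\eps)t)\le C_\eps k$. This contradicts the hypothesis if the constant there is large enough. For the last assertion, take $k=N^{1-\alpha-\eps/2}$ and apply Lemma~\ref{l_Jlower} with small fixed parameters.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c_trans}]
By transitivity, $c_xg_p(x,x)=\tau(p)/N$. So the lower bound follows from Lemma~\ref{l_Jlower} and Theorem~\ref{t_main}~(i).

For the upper bound, let $s\ge\eps^{-2}\tau(q)$ and $b=\sqrt{2s/m}$. Since $g_q(x,x)=\tau(q)/m$, we have $\IP[|\varphi(x)|>b]\le e^{-s/\tau(q)}\le e^{-1}$. By the Gaussian correlation inequality~\cite{Roy14},
\[
 \IP\big[\max|\varphi|\le b,\ \|\varphi\|^2\le2\tau(q)\big]\ge\tfrac12\exp\big(-2Ne^{-s/\tau(q)}\big).
\]
On this event, $\Theta(\varphi)\le\frac12\|\varphi+b\|^2\le(1+\eps)^2s$. By~\eqref{density},
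\[
 J\big((1+\eps)^2s\big)\le1+\tfrac12D(q)+2Ne^{-s/\tau(q)} .
\]
A function of mean zero satisfies $\|f\|^2\le mN\D(f)$, so $\lambda_2\ge m^{-2}$. The inequality $\ln(1+y)\le\frac y{1+y}(1+\ln(1+y))$ then gives $D(q)\le Cq\tau(q)\ln m$. Take $s=t/(1+\eps)^3$, apply Theorem~\ref{t_main}~(ii), and rename~$\eps$.
\end{proof}

\subsection{Proof of Theorem~\ref{t_cond}}

Put $k=1+I(t)$. By the hypothesis and Theorem~\ref{t_main}~(ii), $J((1-\eps)t)/k\to\infty$ for every $\eps\in(0,\frac12)$. By a diagonal argument, choose $K$ so that $K/k\to\infty$ and still $J((1-\eps)t)/K\to\infty$ for every such~$\eps$. Let $q=K/t$. By~\eqref{rough} and Lemma~\ref{l_profile}~(b), $\tau(q)=o(t)$. By Lemma~\ref{l_tree}, $D(q)\le2K$ eventually.

Take $\psi$ and~$\Omega$ from Lemma~\ref{l_coupling}. If $\psi\in\Omega$, then either $\Theta(\varphi)\le(1-\eps)t$ or $\|\psi\|^2\ge2(1-\eps)t$. By~\eqref{density}, the first event has probability at most $e^{-2K}$ eventually. For the second, note that $\|\psi-\varphi\|^2=2/q=o(t)$, that $\IE\|\varphi\|=o(\sqrt t)$, and that $\|\cdot\|$ is $q^{-1/2}$-Lipschitz for the norm $\D_q^{1/2}$. By Gaussian concentration, its probability is at most $e^{-(1-\eps-o(1))K}$. As $\eps$ is arbitrary,
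\begin{equation}
\label{Omega}
 \IP[\psi\in\Omega]\le e^{-(1-o(1))K}.
\end{equation}

Let $v=\IE[\psi\mid\psi\in\Omega]$. This function is invariant under automorphisms. Since $\Omega$ is convex, the conditional law has a log-concave density with respect to the law of~$\psi$. Such a law has covariance at most~$g_q$~\cite{BL76} and satisfies the same concentration inequality as~$\psi$~\cite{Led01}. Therefore, for $r>0$,
\[
 \IP\big[\|\psi-v\|\ge\sqrt{\tau(q)}+r\;\big|\;\psi\in\Omega\big]\le e^{-qr^2/2}.
\]
Combine this with~\eqref{Omega}, and apply~\eqref{coupling} to $F=\{f:\|f-v\|\ge\sqrt{\eps t}\}$. We obtain
\[
 P\big[\T\le t,\ \|\sqrt{2\ell^t}-v\|\ge\sqrt{\eps t}\big]
 \le e^{-(\eps/2-o(1))K}=o\big(P[\T\le t]\big).
\]
Thus $\|\sqrt{2\ell^t}-v\|/\sqrt t\to0$ in conditional probability. Since $\|\sqrt{2\ell^t}\|^2=2t$, this forces $\|v\|^2\sim2t$. Finally, by Cauchy--Schwarz,
\[
 \sum_xc_x\big|2\ell^t(x)-v(x)^2\big|\le\|\sqrt{2\ell^t}-v\|\,\|\sqrt{2\ell^t}+v\| .
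\]
The theorem follows with $\sigma(x)=c_xv(x)^2/\|v\|^2$. \qed

\end{document}
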